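# Logarithmic bounds for eigenfunction periods over arbitrary hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Canzani–Galkowski conjecture: on a manifold with Anosov geodesic flow, the period of an eigenfunction over any smooth submanifold gains a factor $(\log\lambda)^{-1/2}$ over the universal bound. On nonpositively curved surfaces we prove the same gain for every curve that has no point at which its geodesic curvature vanishes and its normal geodesic is entirely flat. A single such point can destroy the bound.

## 1. Introduction

Let $M$ be a smooth closed Riemannian manifold of dimension $n\ge2$, and let $e_j$ be an orthonormal basis with $-\Delta e_j=\lambda_j^2e_j$. Let $H$ be a smooth submanifold of codimension $k$, and let $w\in C_c^\infty(H)$. Zelditch [Ze] proved that $\int_Hwe_j=O(\lambda_j^{(k-1)/2})$. We study the improvement

$$\sum_{\lambda\le\lambda_j\le\lambda+1/\log\lambda}\Big|\int_Hwe_j\Big|^2\le C\|w\|_\infty^2\frac{\lambda^{k-1}}{\log\lambda},\qquad\lambda\ge\lambda_0(w),\tag{1}$$

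and its quasimode form, in which $h=1/\lambda$:

$$\Big|\int_Hwu\Big|\le C\|w\|_\infty\lambda^{\frac{k-1}2}\Big(\frac{\|u\|_{L^2}}{\sqrt{\log\lambda}}+\lambda\sqrt{\log\lambda}\,\big\|(1-h^2\Delta)^{\frac{k-3}4}(h^2\Delta+1)u\big\|_{L^2}\Big).\tag{2}$$

Testing (2) on spectral clusters gives (1).

### Previous results

Following Chen and Sogge [CS], Sogge, Xi and Zhang [SXZ] obtained the logarithmic gain for geodesics on negatively curved surfaces, allowing some vanishing of the curvature. Wyman [W1] obtained it for curves $\gamma$ on nonpositively curved surfaces under the hypothesis

$$\kappa_\gamma\ne\mathbf k(\mathbf n)\quad\text{and}\quad\kappa_\gamma\ne\mathbf k(-\mathbf n).\tag{3}$$

Here $\kappa_\gamma$ is the geodesic curvature, and $\mathbf k(\pm\mathbf n)$ are the curvatures of the two tangent horocycles. In [W2] he treated hypersurfaces under a rank condition, which on surfaces is the signed version of (3).

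The strongest results known to me are those of Canzani and Galkowski. Let $\mathcal S_H$ be the set of unit normals at which the tangent space of the unit normal bundle is the sum of its intersections with the stable and unstable spaces. Let $\mathcal A_H\subset\mathcal S_H$ be the subset where both intersections are nonzero. By [CG2, Theorem 6], (2) holds in either of the following cases:

* $M$ has no focal points, and $\mathcal S_H$ has no point over $\operatorname{supp}w$;
* the geodesic flow is Anosov, and $\mathcal A_H$ has no point over $\operatorname{supp}w$.

This contains [W1] and covers all curves on Anosov surfaces. They also treat geodesics on nonpositively curved surfaces under an integrated curvature condition. After their Theorem 4 they conjecture that (2) holds for every $H$ when the flow is Anosov. In dimension $n\ge3$, a little-$o$ gain for every $H$ was proved in constant negative curvature [CG1].

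### New results

**Theorem 1.** *Suppose the geodesic flow of $M$ is Anosov, as it is when $M$ has negative curvature. Then (1) and (2) hold for every closed embedded submanifold $H$, with $C=C(M,H)$.*

The main case is $k=1$, $n\ge3$. To my knowledge, even $\int_He_j=o(1)$ was unknown there for general $H$ in variable negative curvature.

**Theorem 2.** *Let $M$ be a closed surface with curvature $K\le0$, and let $H=\gamma$ be an immersed curve. Suppose that at each point of $\operatorname{supp}w$, either $\kappa_\gamma\ne0$ or $K$ does not vanish identically on the complete geodesic normal to $\gamma$. Then (1) and (2) hold, with $C$ depending on $M$, $\gamma$ and $\operatorname{supp}w$.*

Thus (3) is replaced by the condition that $\kappa_\gamma,\mathbf k(\mathbf n),\mathbf k(-\mathbf n)$ *do not all vanish*. The flow need not be Anosov, and the curve may have horocyclic curvature on a set of positive measure.

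The remaining hypothesis cannot be dropped even at one point. On $\mathbb R^2/2\pi\mathbb Z^2$, take $\gamma(s)=(s,e^{-1/s^4})$ near $s=0$ and the eigenfunctions $e^{i\lambda x_2}$, $\lambda\in\mathbb N$. Put $s_\lambda=(\log\lambda)^{-1/4}$ and fix $\theta\in(0,1)$. The phase tends to zero uniformly for $|s|\le(1-\theta)s_\lambda$. The region $|s|\ge(1+\theta)s_\lambda$ contributes $O(\lambda^{-c})$ by van der Corput's lemma. So the period is $(2w(0)+o(1))(\log\lambda)^{-1/4}$.

We enlarge the range of validity of (1) and do not improve its rate. For windows of this width the rate is optimal, by the Kuznecov formula [Ze].

### Method

Sections 2 and 3 reduce both theorems to counting returns of the normal bundle to itself with high-order contact. Sections 4 and 5 show that too many returns would produce a compact invariant set of Legendrian jets, saturated by stable and unstable discs. Section 6 shows that such a set contradicts Gromov hyperbolicity.

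Several ideas have precedents. Localization to one normal direction appears in [W2], and contraction along returns is used in [CG2]. Section 4 is in the spirit of Yomdin's theory and of the Pesin–Sinai construction of $u$-Gibbs measures; compare [BB]. Joint integrability to high order is a theme of [EPZ].

## 2. Preliminaries

Put $d=n-1$. Let $X=SM$ with the Sasaki metric, let $\phi_t$ be the geodesic flow, and let $\vartheta$ be the contact form. Unit normal bundles are Legendrian: they have dimension $d$, and $\vartheta$ and $d\vartheta$ vanish on them.

### Anosov geodesic flows

We use the following standard facts [Kl, Eb, Ru, Kn]. Write $|xy|$ for distance in the universal cover $\tilde M$, and $c_p$ for the geodesic with initial vector $p$.

**(A1)** There are no conjugate points, and $\ker\vartheta=E^u\oplus E^s$ is a continuous invariant splitting into $d\vartheta$-isotropic subspaces. In Jacobi field coordinates these are the graphs of symmetric operators $U^u,U^s$, with $U^u-U^s$ positive definite.

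**(A2)** $\tilde M$ is Gromov hyperbolic: for some $\delta_0$ and all quadruples of points,
$$|xy|+|zw|\le\max(|xz|+|yw|,\ |xw|+|yz|)+\delta_0 .$$

**(A3)** The strong stable and unstable leaves $W^s,W^u$ in $S\tilde M$ are unit normal fields of horospheres, and Busemann functions have uniformly Lipschitz gradients. Consequently the distance along a leaf is bounded in terms of the distance between footpoints: project the segment joining the footpoints to the horosphere along gradient lines.

We need one consequence.

**(A4)** If $q\in W^u(p)$ is at leaf distance in $[r,1]$ from $p$, where $r>0$, then $|c_p(t)c_q(t)|\ge2t-C(r)$ for $t\ge0$. The same holds for $W^s$ in backward time.

Indeed, expansion and (A3) give $t_0=t_0(r)$ with $|c_p(t_0)c_q(t_0)|>2\delta_0+3$. For Gromov products based at $c_p(0)$ and $t\ge t_0$, two applications of (A2) give
$$t_0-1-\delta_0>(c_p(t_0)|c_q(t_0))\ge\min\{t_0-1,\ (c_p(t)|c_q(t))\}-\delta_0.$$
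Hence $(c_p(t)|c_q(t))\le t_0$, which is (A4).

### A compactification of jet space

Let $T_p^{(i)}X=(\mathfrak m_p/\mathfrak m_p^{i+1})^*$, where $\mathfrak m_p$ is the ideal of functions vanishing at $p$. For a germ of $d$-dimensional submanifold $\Sigma$ at $p$, put
$$\xi_m(\Sigma,p)=\big(T_p^{(i)}\Sigma\big)_{1\le i\le m}.$$
This is a point of a compact bundle $G_m\to X$ whose fibre is a product of Grassmannians.

The Plücker and Segre maps embed $G_m$ in $\mathbb P(V_m)$, where $V_m\to X$ is a vector bundle on which $\phi_t$ acts smoothly and *linearly*. The flow on $G_m$ has Lipschitz constant at most $e^{C_m|t|}$. We choose metrics for which the projections $G_{m+1}\to G_m\to X$ are 1-Lipschitz.

Let $J_m\subset G_m$ be the set of all $\xi_m(\Sigma,p)$. If $\Sigma$ is a graph $\{(z,h(z))\}$ in a chart, then $T_p^{(i)}\Sigma$ has the basis
$$\delta_\alpha:f\mapsto\partial_z^\alpha[f(z,h(z))],\qquad1\le|\alpha|\le i.\tag{4}$$
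Consider the affine chart of $G_m$ in which the $i$-th subspace is dual to the polynomials in $z$ of degree at most $i$ vanishing at $p$. Along $J_m$, some of the affine coordinates are the derivatives $h_\alpha=\partial^\alpha h$, $|\alpha|\le m$, and the others are polynomials in these. So $J_m$ is the usual jet manifold, it is embedded in $G_m$, and it is closed in each such chart.

For $\xi=\xi_{m+1}(\Sigma,p)$, let $\kappa_m(\xi)$ be the norm of the derivative at $p$ of $q\mapsto\xi_m(\Sigma,q)$. A subset of $J_{m+1}$ is relatively compact exactly when its projection is relatively compact in $J_m$ and $\kappa_m$ is bounded on it. Note that $J_1=G_1$.

A Lipschitz map into $J_m$ is *holonomic* if $dh_\alpha=\sum_ih_{\alpha+e_i}dz_i$ along it for all $|\alpha|<m$. The jets of a fixed submanifold form a holonomic map. The condition is preserved by the flow and by uniform limits with bounded Lipschitz constants.

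### Returns

Let $H$ be a hypersurface. A *patch* is a piece $\Lambda=\{\mathbf n(x):x\in[0,1]^d\}$ of one unit normal field over a coordinate cube in $H$. We identify $x$ with $\mathbf n(x)$. A triple $(x,y,t)$ is an *$(\ell,\varepsilon)$-return* if
$$\operatorname{dist}\big(\phi_t\xi_\ell(\Lambda,x),\ \xi_\ell(\Lambda,y)\big)\le\varepsilon.$$

We use two kinds of patches.

* $\Lambda$ is *expanding* if there are $L\in\mathbb N$ and a neighbourhood $O\subset G_1$ of its tangent planes such that $|d\phi_tv|\ge2|v|$ whenever $t\ge L$, $F\in O$ and $v\in F\cap\ker\vartheta$.
* $\Lambda$ is *mixed* if the flow is Anosov and $x=(x',x'')\in\mathbb R^a\times\mathbb R^b$ with $a,b\ge1$, where the tangent spaces of the $x'$-slices meet $E^s$ trivially and those of the $x''$-slices meet $E^u$ trivially.

**Lemma 3.** *In Theorem 1 with $k=1$, and in Theorem 2, every point of $\operatorname{supp}w$ lies under the interior of an expanding or mixed patch.*

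*Proof.* Let $F$ be the tangent plane of the normal field at the point. Suppose first that the flow is Anosov. If $F\cap E^s=0$, a small patch is expanding. If $F\cap E^u=0$, reverse the normal. Otherwise choose coordinates whose $x''$-directions span $F\cap E^s$ at the point. A small patch is then mixed.

In Theorem 2, $F$ corresponds to a solution of $j''+Kj=0$ with $j(0)=1$ and $j'(0)=\pm\kappa_\gamma$. The hypothesis says that $j$ is not constant. Since $|j|$ is convex, $|j(t_0)|>2$ for some $t_0$. After possibly reversing the normal, $t_0>0$. All solutions with nearby initial direction satisfy $|j(t_0)|>2|j(0)|$ and $|j'(0)|\le C|j(0)|$. By convexity they satisfy $|j(t)|\ge(t/t_0)|j(0)|$ for $t\ge t_0$. So a small patch is expanding. ∎

For $1/\varepsilon\in\mathbb N$, partition $[0,1]^d$ into cubes of side $\varepsilon$. A *matching at time $t$* is a family of $(\ell,\varepsilon)$-returns $(x_i,y_i,t_i)$ with $|t_i-t|\le2$, such that the $x_i$ lie in distinct cubes and the $y_i$ lie in distinct cubes.

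**Theorem 4.** *For a mixed patch there is $\ell\ge3$ such that, for all integers $t\ge\ell$ and all $\varepsilon\le e^{-\ell t}$, every matching at time $t$ has at most $t^{-4}\varepsilon^{-d}$ elements.*

## 3. Proof of Theorems 1 and 2, assuming Theorem 4

### First reductions

Suppose $k\ge2$. Every tangent plane of the unit normal bundle contains a vertical vector $v\ne0$. Its unstable and stable components are $(z,U^uz)$ and $-(z,U^sz)$ for some $z\ne0$. At a point of $\mathcal S_H$ both components lie in this isotropic plane. This forces $\langle(U^u-U^s)z,z\rangle=0$, contrary to (A1). So $\mathcal S_H=\emptyset$, and [CG2, Theorem 6] applies.

From now on $k=1$. Then (1) implies (2). Indeed, with $\mathcal L=\log\lambda$, Cauchy–Schwarz reduces (2) to
$$\sum_j\frac{|\int_Hwe_j|^2}{\mathcal L^{-1}+\mathcal L(\lambda_j-\lambda)^2}\le C\|w\|_\infty^2.$$
By (1), the numerators sum to at most $C\|w\|_\infty^2/\mathcal L$ on each interval of length $1/\mathcal L$ in $[\lambda/2,\infty)$. The terms with $\lambda_j<\lambda/2$ contribute $O_w(1/\lambda)$.

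By a partition of unity, we may assume that $w$ is supported under the interior of an expanding or mixed patch. Take Fermi coordinates $(x,s)$, $|s|<s_0\le1/10$, with $\partial_s=\mathbf n$ on $H$ and volume element $J^2dx\,ds$. Let $\Pi$ be the spectral projector of $P=\sqrt{-\Delta}$ onto $[\lambda,\lambda+1/\log\lambda]$. For $u=\Pi u$ of norm one, set
$$F(s)=\int w(x)J(x,0)J(x,s)u(x,s)\,dx,\qquad\text{so that}\quad F(0)=\int_Hwu.$$
Integration by parts in $x$ gives $\|F''+\lambda^2F\|_{L^2}\le\lambda E$, where $E=C\|w\|_\infty/\log\lambda+C_w/\lambda$. Duhamel's formula gives $F=c_+e^{i\lambda s}+c_-e^{-i\lambda s}+O(E)$. For a fixed $\theta\in C_c^\infty(-s_0,s_0)$ of integral one, it follows that
$$|F(0)|\le2\sum_\pm\Big|\int\theta(s)e^{\mp i\lambda s}F(s)\,ds\Big|+CE.$$
Since $\Pi$ commutes with complex conjugation, it is enough to prove
$$\|\Pi v\|^2\le C\|g\|_\infty^2/\log\lambda\qquad(\lambda\ge\lambda_0(g))$$
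for $v=g(x,s)e^{i\lambda s}$, with $g$ smooth and compactly supported in the chart. Normalize $\|g\|_\infty=1$.

Let $T=c\log\lambda$, with $c\in(0,1)$ chosen last. Take an even Schwartz function $\Psi\ge0$ with $\Psi\ge1$ on $[-1,1]$ and $\operatorname{supp}\hat\Psi\subset[-1,1]$. Take an even $b_0\in C_c^\infty(-1,1)$ whose integer translates sum to one. For $t\in\mathbb Z$ put
$$U_t=\int b_0(\tau-t)\hat\Psi(\tau/T)e^{-i\tau(P-\lambda)}d\tau.$$
Then $\|U_t\|\le C$, $U_{-t}=U_t^*$, and $\Psi(T(P-\lambda))=(2\pi T)^{-1}\sum_tU_t$. So it suffices to show
$$\sum_{0\le t\le T+1}|\langle U_tv,v\rangle|\le C.\tag{5}$$

### Only returns contribute

Call a quantity *tame* if it is $O(e^{CT})$, and call a function tame if each of its derivatives is.

We use the Hadamard parametrix on manifolds without conjugate points ([Be, Bo], with the derivative bounds of [Ke]). For $3\le t\le T+1$, up to an operator of norm $O(e^{CT}\lambda^{-1})$, the kernel of $U_t$ is a sum over a tame number of deck transformations of terms $\lambda^{d/2}Ae^{i\lambda r}$. Here $r$ is the distance between the corresponding lifts, $A$ is supported in $|r-t|\le1$, and $A$ and $r$ are tame there.

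**Lemma 5.** *Fix $\ell\ge1$ and $K$. Let $g_1,g_2$ be tame functions supported in $\operatorname{supp}g$, and let $3\le t\le T+1$. Suppose there is no $(\ell,e^{-KT})$-return $(x,y,t')$ with $|t'-t|\le2$ and with $x,y$ in the projections to $H$ of $\operatorname{supp}g_1,\operatorname{supp}g_2$ respectively. Then*
$$\langle U_t(g_1e^{i\lambda s}),g_2e^{i\lambda s}\rangle=O\big(e^{CT}\lambda^{-1/(\ell+1)}\big).$$

*Proof.* Each term is $\lambda^{d/2}$ times an oscillatory integral with tame amplitude and phase $\psi=r(x,s;y,s')+s-s'$. Let $\eta=e^{-K_1T}$ with $K_1$ large. Write $B\preceq B'$ for $B\le Ce^{CT}B'$ with $C$ independent of $K_1$.

Cut the amplitude into a tame number of pieces of diameter $\eta^2$, and choose a point in the support of each piece. If $|\nabla\psi|\ge\eta$ at that point, repeated integration by parts handles the piece.

Otherwise the connecting geodesic has direction within $C\eta$ of $\partial_s$ at both ends. On the normal spaces of the geodesic, the mixed Hessian of $r$ is minus the inverse of the Jacobi tensor with initial data $(0,\mathrm{Id})$. Hence $\|\psi_{xy}^{-1}\|\preceq1$, and the Hessian of $\psi$ in $(x,y)$ has at least $d$ eigenvalues of modulus $\succeq1$.

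Rotate $(x,y)$ to coordinates $(\zeta,z)\in\mathbb R^d\times\mathbb R^d$ with $\|\psi_{\zeta\zeta}^{-1}\|\preceq1$, and regard $s,s'$ as parameters. For $K_1$ large, the implicit function theorem solves $\psi_\zeta=0$ by a function $\zeta(z)$ with derivatives $\preceq1$, whose graph passes within distance $\preceq\eta$ of the chosen point. Stationary phase in $\zeta$ cancels the factor $\lambda^{d/2}$. Up to a tame multiple of $\lambda^{-1}$, it leaves an integral with tame amplitude and phase $\psi_0(z)=\psi(\zeta(z),z)$.

Let $z_0$ be the $z$-coordinate of the chosen point. Suppose $|\partial^\alpha\psi_0(z_0)|\ge\eta$ for some $1\le|\alpha|\le\ell+1$. Then a directional derivative of that order has modulus at least $c\eta$ on the whole piece. Van der Corput's lemma, or integration by parts if $|\alpha|=1$, gives the asserted bound.

It remains to exclude the case in which all these derivatives are smaller than $\eta$. Write the graph as $(x(z),y(z))$. Along it, $\psi_x$, $\psi_y$ and $\psi-\psi_0(z_0)$ have $\ell$-jets of size $O(\eta)$ at $z_0$. Differentiating $\psi_x$ and $\psi_y$ once and using $\|\psi_{xy}^{-1}\|\preceq1$, we find that $dx/dz$ and $dy/dz$ have inverses of norm $\preceq1$.

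The tangential components of the initial and final velocities of the geodesic are $-\psi_x$ and $\psi_y$. Therefore, with $t'=\psi_0(z_0)$, the immersions
$$z\mapsto\phi_{t'}\mathbf n(x(z)),\qquad z\mapsto\mathbf n(y(z))$$
have $\ell$-jets at distance $\preceq\eta$. So the $x$- and $y$-coordinates of the chosen point form a return of order $\ell$ and accuracy $\preceq\eta$, with $|t'-t|\le2$. For $K_1$ large this contradicts the hypothesis. ∎

If $c$ is small, the errors from Lemma 5 in the two cases below sum to $o(1)$.

### Mixed patches

Take $\ell$ from Theorem 4 and $\varepsilon=1/\lceil e^{2\ell T}\rceil$. For $\ell\le t\le T+1$ choose a maximal matching, and let $\mathcal E$ be the union of the cubes it uses at either end. Then $|\mathcal E|\le2t^{-4}$. By maximality, every return with $|t'-t|\le2$ has an endpoint in $\mathcal E$.

Choose a tame cutoff $0\le\varphi(x)\le1$, equal to one near $\mathcal E$, with $\|\varphi\|_2\le Ct^{-2}$. Lemma 5 applies to $\langle U_t(1-\varphi)v,(1-\varphi)v\rangle$. The rest of $\langle U_tv,v\rangle$ is $O(t^{-2})$ because $\|U_t\|\le C$. This proves (5).

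### Expanding patches

Let $\varepsilon=1/\lceil e^{KT}\rceil$ with $K$ large, and consider $(1,\varepsilon^2)$-returns. Take a tame partition of unity $\varphi_Q$ subordinate to the doubles $2Q$ of the $\varepsilon$-cubes. For each $Q$, let $t_1(Q)<t_2(Q)<\cdots$ be the integers $t\in[L+2,T+1]$ for which there is a return $(x,y,t')$ with $y\in2Q$ and $|t'-t|\le2$.

Let $F_Q$ be the tangent plane of $\Lambda$ at the centre of $Q$. At each such time $t'$, the plane $\phi_{-t'}F_Q$ is within $e^{CT}\varepsilon$ of a tangent plane of $\Lambda$, so it belongs to $O$. Applying the expansion property between every $(L+4)$-th return gives
$$\|d\phi_{-t_i(Q)}|_{F_Q}\|\le Ce^{-c'i}.$$
By Taylor's formula, $\phi_{-t_i(Q)}(2Q)$ has diameter at most $Ce^{-c'i}\varepsilon+e^{CT}\varepsilon^2\le C'e^{-c'i}\varepsilon$. The initial points of the corresponding returns therefore lie within $Ce^{-c'i}\varepsilon$ of an orbit segment of length 4. Since $\Lambda$ lies in a hypersurface transverse to the flow, they lie in a bounded number of balls of radius $Ce^{-c'i}\varepsilon$.

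Let $N_{t,i}$ be the number of cubes with $t_i(Q)=t$, and let $\varphi_{t,i}$ be the sum of their $\varphi_Q$. Then $\|\varphi_{t,i}\|_2^2\le C\varepsilon^dN_{t,i}$. There is a tame cutoff $\varphi'_{t,i}$, equal to one near the associated initial points, with $\|\varphi'_{t,i}\|_2^2\le Ce^{-c'i}\varepsilon^dN_{t,i}$. By Lemma 5, the sum in (5) is at most
$$C+\sum_{t,i}|\langle U_t\varphi'_{t,i}v,\varphi_{t,i}v\rangle|\le C+C\sum_ie^{-c'i/2}\,\varepsilon^d\sum_tN_{t,i}\le C,$$
because $\sum_tN_{t,i}\le\varepsilon^{-d}$. This proves Theorem 2 and reduces Theorem 1 to Theorem 4.

## 4. Regularity of expanding submanifolds

Fix $m$. Embed $X$ isometrically in a Euclidean space, and embed $V_m$ in a trivial Euclidean bundle. Fix $c_0,\chi>0$.

A *sheet* is an $a$-dimensional submanifold $D\subset X$, possibly incomplete or disconnected, such that
$$|d\phi_{t+t'}v|\ge c_0e^{\chi t}|d\phi_{t'}v|\qquad(v\in TD,\ t,t'\ge0),$$
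together with nowhere vanishing smooth sections $\omega$ of $\bigwedge^aTD$ and $\sigma$ of $V_m|_D$. It carries the measure $\mu=|\omega|^{-1}\mathrm{vol}$. The forward flow transports sheets, their sections and their measures.

Let $\nabla$ be the tangential gradient, applied to Euclidean components. Given $\nu\ge3$ and $r_0>0$, the *regularity radius* $\rho(p)$ is the supremum of those $r\le r_0$ for which the closed intrinsic ball $\bar B(p,r)$ is compact and, on this ball,
$$|\nabla^i\omega|\le r^{-i}|\omega|,\qquad|\nabla^i\sigma|\le r^{-i}|\sigma|\qquad(1\le i\le\nu).$$
The function $\rho$ is positive and 1-Lipschitz.

Since $\omega$ determines $TD$, there is a small constant $c_1$ such that $B(p,10c_1\rho(p))$ is a graph of small slope over a domain in $T_pD$. After rescaling by $\rho(p)$, this graph has bounded $C^{\nu+1}$ norm, and the density of $\mu$ on it is comparable to a constant.

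Put $B_p=B(p,c_1\rho(p))$. The set $\{p:q\in B_p\}$ lies between $B(q,c_1\rho(q)/2)$ and $B(q,2c_1\rho(q))$. Fubini's theorem therefore gives
$$\int_D\Big(\operatorname*{avg}_{B_p}F\Big)d\mu(p)\asymp\int_DF\,d\mu\qquad(F\ge0),\tag{6}$$
where averages are taken with respect to $\mu$ and the constants do not depend on $r_0$.

**Lemma 6.** *One can choose $\nu$, $\beta\in(0,\frac12]$, $L$, $r_0$ and $\eta_0>0$, independently of the sheet, so that the following hold. Write $\rho_t(p)$ for the regularity radius of $\phi_tD$ at $\phi_tp$.*

*(a) $\rho_t\ge c\rho$ for $0\le t\le L$.*

*(b) $\int\rho_L^{-\beta}d\mu\le\frac12\int\rho^{-\beta}d\mu+C\mu(D)$.*

*(c) If $\omega/|\omega|$ and $\sigma/|\sigma|$ oscillate by at most $\eta_0$ on $B_p$, then $\rho_L(p)\ge\min(r_0,2\rho(p))$.*

*Proof.* Let $A=d\phi_L$, acting also on exterior powers. Let $\omega'=A\omega$ and $\sigma'$ be the transported sections, viewed as functions on $D$. The tangential gradient of $\phi_LD$ pulls back to $N\nabla$, where $N$ is the inverse transpose of $A|_{TD}$, extended by zero. Thus $e^{-CL}\le|N|\le Ce^{-\chi L}$. Moreover,
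$$|\omega'|^2\langle Nv,e\rangle=\langle e\wedge A(\iota_v\omega),A\omega\rangle .$$
So $|\omega'|^2N$ is polynomial in $A$ and quadratic in $\omega$.

Fix $p$ and rescale so that $\rho(p)=1$. On $B(p,10c_1)$, the derivatives of orders $1,\dots,\nu$ of $A$ and of the action on $V_m$ are $O_{L,\nu}(r_0)$. If $r_0$ is small in terms of $L$ and $\nu$, each of the three functions $g=\omega',\ \sigma',\ |\omega'|^2N$ satisfies
$$\|g\|_{C^\nu}\le Ce^{C_1L}\inf|g|\tag{7}$$
on this ball. Here $C_1$ is independent of both $\nu$ and $L$. In the estimates below, $C$ and $c$ may depend on $\nu$ but not on $L$. Fix $\nu>\max(3,4C_1/\chi)$, and put $\delta=e^{-\chi L/4}$.

For $K\ge1/c_1$, call $q\in B_p$ *$K$-good* if $|\nabla^ig|\le K^i|g|$ on $B(q,1/K)$ for all three $g$ and all $i\le\nu$. On that ball $|\nabla^iN|\le CK^i|N|$. The Leibniz rule then gives $|(N\nabla)^i\omega'|\le(CKe^{-\chi L})^i|\omega'|$, and likewise for $\sigma'$. The image of the ball contains a compact intrinsic ball of radius $ce^{\chi L}/K$ about $\phi_Lq$. In the original scale,
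$$\rho_L(q)\ge\min\big(r_0,\ ce^{\chi L}K^{-1}\rho(p)\big).\tag{8}$$
By (7), every point is $Ce^{C_1L}$-good. The same reasoning applies to $\phi_t$ for $0\le t\le L$, which proves (a) once $L$ is fixed.

For (b), cover $B_p$ by a grid of cubes $Q$ of side $\delta$ in graph coordinates, and rescale each to unit size. On $2Q$, the function $g$ differs in $C^\nu$ from its Taylor polynomial $g_Q$ of degree $\nu-1$ by at most $C\delta^\nu e^{C_1L}\inf|g|$. For large $L$ this is at most $\frac12\inf|g|$. Hence $|g|\asymp|g_Q|$ and $\|g\|_{C^\nu(2Q)}\le C\sup_Q|g_Q|$.

By the Remez inequality [BG], $|g_Q|\ge\delta\sup_Q|g_Q|$ outside a proportion $C\delta^{1/\nu}$ of $Q$. Within distance $c\delta$ of a nonexceptional point we then have $|g|\ge c\delta\|g\|_{C^\nu(2Q)}$. Undoing the last rescaling, all but a proportion $C\delta^{1/\nu}$ of $B_p$ is $C\delta^{-2}$-good. By (8),
$$\operatorname*{avg}_{B_p}\rho_L^{-\beta}\le r_0^{-\beta}+C\big(e^{-\beta\chi L/2}+\delta^{1/\nu}e^{\beta C_1L}\big)\rho(p)^{-\beta}.$$
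Choose $\beta<\chi/(4\nu C_1)$, then $L$ large, then $r_0$. Integrating and using (6) gives (b).

For (c), interpolation shows that the derivatives of orders $1,\dots,\nu-1$ of the two normalized sections are $O(\eta_0^{1/\nu})$ on $B(p,c_1/2)$. Form the three functions $g$ using the normalized sections. If $\eta_0$ and $r_0$ are small in terms of $L$, their derivatives of these orders are at most $|g|$. Their derivatives of order $\nu$ are at most $Ce^{C_1L}|g|\le C\delta^{-\nu}|g|$. Restoring the factors $|\omega|$, $|\sigma|$, $|\omega|^2$ costs only a constant. So $p$ is $C\delta^{-1}$-good, and (8) gives (c). ∎

Iterating (b) and using (a), we obtain
$$\int\rho_\tau^{-\beta}d\mu\le C2^{-\tau/L}\int\rho^{-\beta}d\mu+C\mu(D),\qquad\tau\ge0.\tag{9}$$
All the parameters depend on $m$. We write $\beta_m$ when this matters.

## 5. Many returns produce a saturated set of jets

Call a Legendrian plane *split* if it equals $F^u\oplus F^s$, where $F^u\subset E^u$ has dimension $a$ and $F^s\subset E^s$ has dimension $b$. This is a closed condition.

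**Proposition 7.** *Suppose Theorem 4 fails. Then for every $m\ge2$ there is a nonempty compact flow-invariant set $Y\subset J_m$ with the following properties.*

1. *The tangent plane of each $\zeta\in Y$ is split, say $F^u\oplus F^s$ at the base point $p$.*
2. *There are discs $\mathcal D^u_\zeta\subset W^u(p)$ and $\mathcal D^s_\zeta\subset W^s(p)$, centred at $p$ and with tangent spaces $F^u$ and $F^s$ there, which have holonomic lifts to $Y$ through $\zeta$.*
3. *The radii of these discs, their $C^{1,1}$ bounds, and the Lipschitz constants of the lifts are uniform in $\zeta$.*

The proof occupies this section. For every $\ell\ge3$ we have a matching with more than $t^{-4}\varepsilon^{-d}$ elements, where $t\ge\ell$ and $\varepsilon\le e^{-\ell t}$. We suppress the index $\ell$. All limits are taken as $\ell\to\infty$.

### Step 1: A random intermediate point of a return

Let $D\subset\Lambda$ be the union of the open $x'$-slices through the centres of the $\varepsilon$-cubes. Their tangent vectors lie in $\ker\vartheta$ and make an angle bounded below with $E^s$. So $D$ is a sheet, with constants independent of $\ell$. Choose $\omega$ so that $\mu$ is the probability measure proportional to $dx'$. For each $m$, let $\sigma$ be a fixed smooth lift of $\xi_m(\Lambda,\cdot)$ to $V_m$.

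The regularity radius of $D$ is at least a constant times the distance to the boundary. Thus (9) gives
$$\sup_{\tau\ge0}\int_D\rho_\tau^{-\beta_m}d\mu\le C_m.\tag{10}$$

Pick a return uniformly at random from the matching, and let $t'$ be its time. Replace its initial point by a uniformly random point $x$ of $D$ in the same cube. The law of $x$ is $f\mu$ with $f\le t^4$.

Put $I=\lfloor\sqrt t\rfloor$ and $S=t/I$, and fix $K>5/\beta_1$. Let $Z$ be the union of the faces of a cubic grid of mesh $t^{-K}$ in the ambient Euclidean space. By averaging over translates of the grid, we can arrange that
$$\sum_{i=0}^I\int_D\operatorname{dist}(\phi_{iS}p,Z)^{-1/2}d\mu(p)\le Ct^{K+1}.\tag{11}$$
The open sets $D_j=D\setminus\bigcup_{0\le i\le j}\phi_{-iS}(Z\cap X)$ have full measure. Let $f_j\le t^4$ be the conditional expectation of $f$ on the connected components of $D_j$.

Make the same construction for the reversed flow, using the $x''$-slices and the final point of the return. This gives a random point $y$ and densities $f_j^-$.

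The entropies $\int f_j\log f_j\,d\mu$ increase with $j$ and lie in $[0,4\log t]$. By Pinsker's inequality, $\sum_j\|f_{j+1}-f_j\|_1^2\le8\log t$, and the same holds for $f_j^-$. We can therefore choose $j\in\{0,\dots,I-1\}$ such that
$$\|f_{j+1}-f_j\|_1+\|f^-_{I-j}-f^-_{I-j-1}\|_1\to0.$$
Resampling $x$ according to $\mu$ within its component of $D_{j+1}$ produces the law $f_{j+1}\mu$. So we may couple $x$ with a point $x^*$ of law $f_j\mu$ that lies in the same component of $D_{j+1}$ with probability $1-o(1)$. Define $y^*$, with density $f^-_{I-j-1}$, in the same way.

Let $\tau^+$ be uniform on $[(j+\frac13)S,(j+\frac23)S]$ and independent of these choices. Since $|t'-t|\le2$, we can choose $\tau^-$ equal to $t'-\tau^+$ with probability $1-o(1)$, independent of $y^*$, and uniform on $[(I-j-\frac23)S,(I-j-\frac13)S]$. Put
$$p^+=\phi_{\tau^+}x^*,\qquad D^+=\phi_{\tau^+}D_j,\qquad\Lambda^+=\phi_{\tau^+}\Lambda.$$
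Define $p^-,D^-,\Lambda^-$ correspondingly, using $\phi_{-\tau^-}$. Let $\xi_m^\pm=\xi_m(\Lambda^\pm,p^\pm)$. Let $\rho_m^\pm$ and $B_m^\pm$ be the regularity radius and the ball $B_{p^\pm}$ of $D^\pm$, for jet order $m$.

For each fixed $m$ we have four properties.

* **(P1)** $\mathbb E(\rho_m^\pm)^{-\beta_m}\le C_m$.
* **(P2)** $\operatorname{dist}(\xi_m^+,\xi_m^-)\to0$ in probability.
* **(P3)** $\mathbb E\operatorname{avg}_{B_m^\pm}F\le C_m\mathbb EF(p^\pm)$ for every $F\ge0$ on $D^\pm$, which may depend on $\tau^\pm$.
* **(P4)** Shifting $\tau^\pm$ by a fixed amount changes its law by $o(1)$ in total variation.

Property (P4) is clear, and (P3) is (6) applied to each component.

For (P1), the regularity radius of $\phi_{jS}D_j$ at $\phi_{jS}p$ is at least
$$\min\Big(\rho_{jS}(p),\ c\min_{i\le j}\operatorname{dist}(\phi_{iS}p,Z)\Big),$$
because the backward flow increases lengths in the sheet by at most a constant factor. By (10) and (11), its moment of order $-\beta_m$ with respect to $f_j\mu$ is at most $C_mt^{K+5}$. Now apply (9) to each component for the remaining time, which is at least $S/3\ge\sqrt t/3$.

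For (P2), (10) and $f\le t^4$ show that, with probability $1-o(1)$, the radius $\rho_{(j+1)S}(x)$ for jet order 1 exceeds any fixed multiple of $t^{-K}$. At time $(j+1)S$, the component of $x$ in $D_{j+1}$ is connected and lies in one grid cube. It therefore stays in the graph around $\phi_{(j+1)S}x$. Flowing back, $\phi_{\tau^+}x$ and $p^+$ are at distance $O(e^{-\chi S/3})$ in $\phi_{\tau^+}D$. By (P1), the jets of $\Lambda^+$ at these two points differ by $o(1)$ in probability. The same argument applies to $y$ and $p^-$. Finally, the return condition gives
$$\operatorname{dist}\big(\phi_{\tau^+}\xi_m(\Lambda,x),\ \phi_{\tau^+-t'}\xi_m(\Lambda,y)\big)\le C_me^{C_mt}\varepsilon\to0.$$

### Step 2: The limit jets

The variables $(\xi_m^\pm,\rho_m^\pm)_{m\ge1}$ take values in a compact metrizable space. Pass to a subsequence converging in law, and use Skorokhod's representation. We may then assume that, almost surely,
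$$\xi_m^\pm\to\zeta_m\in G_m,\qquad\rho_m^\pm\to\varrho_m^\pm .$$
By (P1), $\mathbb P(\varrho_m^\pm\le r)\le C_mr^{\beta_m}$. In particular $\varrho_m^\pm>0$ almost surely.

Let $Y_m\subset G_m$ be the support of the law of $\zeta_m$. It is compact, and it is flow-invariant by (P4).

The tangent spaces of $D^+$ approach subspaces of $E^u$ uniformly, and those of $D^-$ approach subspaces of $E^s$. The plane $\zeta_1$ contains all limits of $T_{p^\pm}D^\pm$, and $a+b=d$. So every plane in $Y_1$ is split.

Apply (P3) to $F(q)=\operatorname{dist}(\xi_m(\Lambda^\pm,q),Y_m)$. This function is uniformly Lipschitz on the rescaled balls. Along a further subsequence we get, almost surely,
$$\sup_{q\in B_m^\pm}\operatorname{dist}\big(\xi_m(\Lambda^\pm,q),Y_m\big)\to0.\tag{12}$$

We claim that $\zeta_m\in J_m$ almost surely. This is true for $m=1$. Suppose it holds for $m$, and write the germs of $\Lambda^\pm$ as graphs of functions $h^\pm$ in a common chart. Their derivatives up to order $m$ at $p^\pm$ are bounded.

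Choose a convergent sequence of bases of $z$-space, each consisting of $a$ vectors from the projection of $T_{p^+}D^+$ and $b$ from that of $T_{p^-}D^-$. Since $\varrho_m^\pm>0$, a derivative of $h^+$ of order $m+1$ is bounded if it involves one of the first $a$ directions. A derivative of $h^-$ of that order is bounded if it involves one of the last $b$.

So for each $|\alpha|\le m+1$, at least one of the functionals $\delta_\alpha^\pm$ in (4) is bounded. The subsequential limits of these functionals lie in the last subspace of $\zeta_{m+1}$, and they restrict to a basis of the dual of the polynomials in $z$. Thus $\zeta_{m+1}$ lies in the affine chart of Section 2, in which $J_{m+1}$ is closed. This proves the claim.

### Step 3: A small radius requires large derivatives

We show that for each $m$ and all sufficiently small $r$,
$$\mathbb P(\varrho_m^\pm\le r)\le C\sum_{i\ge1}\mathbb P\big(\kappa_m(\zeta_{m+1})\ge c(3/2)^i/r\big).\tag{13}$$

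Take the sign $+$. Write $\rho=\rho_m^+$, and let $\rho'$ be the radius a time $L$ later. By (P4), $\mathbb P(\rho<2r)=\mathbb P(\rho'<2r)+o(1)$. Hence
$$\mathbb P(r\le\rho<2r)\le\mathbb P(\rho\ge r,\ \rho'<2r)+o(1).$$
On the last event, Lemma 6 shows that $\rho\asymp r$ and that one of the two normalized sections oscillates by more than $\eta_0$ on $B_m^+$.

Outside an event of probability $o(1)$, it follows that $\sigma/|\sigma|$ oscillates by more than a fixed $\eta_1>0$. To see this, suppose it does not. Then all the planes $T_q\Lambda^+$, $q\in B_m^+$, are close to one split plane $F^u\oplus F^s$. The space $T_qD^+$ lies in $T_q\Lambda^+$ and is close to a subspace of $E^u$, so it is close to $F^u$. If $\eta_1$ and $r$ are small, $\omega/|\omega|$ also oscillates by less than $\eta_0$, a contradiction.

Therefore $|\nabla(\sigma/|\sigma|)|\ge c/r$ somewhere on $B_m^+$. The second derivatives are $O(r^{-2})$, so $\kappa_m\ge c'/r$ on a fixed proportion of $B_m^+$. By (P3),
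$$\mathbb P(r\le\rho<2r)\le C\,\mathbb P\big(\kappa_m(\xi_{m+1}^+)\ge c'/r\big)+o(1).$$
In the limit, $\mathbb P(r<\varrho_m^+<2r)\le C\,\mathbb P(\kappa_m(\zeta_{m+1})\ge c'/r)$. Summing over the scales $(2/3)^ir$ gives (13).

### Step 4: The Legendrian condition improves the curvature bound

Let $\varrho=\min(\varrho_1^+,\varrho_1^-)$. The definitions give $\kappa_1(\zeta_2)\le C/\varrho$. We claim more: for every $\theta>0$ there is $C_\theta$ such that, almost surely,
$$\kappa_1(\zeta_2)\le\max(\theta/\varrho,\ C_\theta).\tag{14}$$

Work in one of finitely many Darboux charts, so that $\Omega=d\vartheta$ is constant. On a Legendrian submanifold, put $\mathcal C(u,v,w)=\Omega(\partial_u\tilde v,w)$, where $\tilde v$ is a tangent field extending $v$. This form is symmetric in $u,v$ because brackets of tangent fields are tangent. It is symmetric in $v,w$ because $\Omega(\tilde v,\tilde w)=0$. It depends only on the 2-jet, so it is defined and symmetric for $\zeta_2$.

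We also have $\vartheta(\partial_u\tilde v)=-(\partial_u\vartheta)(v)=O(|u||v|)$. The tangent plane is cut out by $\vartheta$ and the forms $\Omega(\cdot,w)$, so $\kappa_1\le C(1+|\mathcal C|)$.

Write $\zeta_1=F^u\oplus F^s$. By symmetry, it is enough to bound $\mathcal C(u,v,w)$ for unit vectors with $v,w$ in the same summand, say $F^u$, and $u$ in either summand.

Let $r\le\varrho$. Along a subsequence, the graphs $B_1^\pm$ and the tangent planes of $\Lambda^\pm$ along them converge in $C^2$. By (12), the limit planes are all split. In the limit disc tangent to $u$, take the curve $q(s)$, $0\le s\le cr$, that lies over a straight line and has initial velocity $u$. Let $\tilde v(s),\tilde w(s)$ be the orthogonal projections of $v,w$ onto the limit plane at $q(s)$. They differ from $v,w$ by $O(s/r)$. The function $g(s)=\Omega(\tilde v(s),w)$ satisfies
$$g(0)=0,\qquad g'(0)=\mathcal C(u,v,w),\qquad|g''|\le Cr^{-2}.$$

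Let $\varpi$ be a modulus of continuity of the Anosov splitting in the charts. Decompose $\tilde v(s)=v^u+v^s$ at $q(s)$. Then $|v^s|\le C(s/r+\varpi(r))$. Since $E^u$ is isotropic, $\Omega(v^u,w)=O(\varpi(r))$. The limit plane is split, so it contains $v^s$. It is also isotropic, so $\Omega(v^s,w)=\Omega(v^s,w-\tilde w(s))$. Altogether,
$$|g(s)|\le C\big((s/r)^2+\varpi(r)\big).$$
Taylor's formula at $s=\theta'r$ gives $|\mathcal C(u,v,w)|\le C(\theta'+\varpi(r)/\theta')/r$. Take $\theta'$ to be a small multiple of $\theta$, and take $r=\min(\varrho,r')$, where $\varpi(r')\le\theta'^2$. This proves (14).

Now let $\Theta(r)=\mathbb P(\varrho\le r)$. By (13) and (14), there is $r_*=r_*(\theta)>0$ such that
$$\Theta(r)\le C\sum_{i\ge1}\Theta\big(c^{-1}\theta(2/3)^ir\big)\qquad(r\le r_*),$$
with $C$ and $c$ independent of $\theta$. The number $\mathcal M=\sup_{r\le r_*}r^{-\beta_1}\Theta(r)$ is finite by Step 2. For $\theta\le c$, the last inequality gives $\mathcal M\le C'\theta^{\beta_1}\mathcal M$. Taking $\theta$ small forces $\mathcal M=0$.

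Thus $\varrho\ge r_*$ almost surely. By (14), $\kappa_1(\zeta_2)$ is bounded by a constant, and so $Y_2\subset J_2$.

### Step 5: Higher jets

Suppose $Y_{m+1}\subset J_{m+1}$ for some $m\ge1$. Then $\kappa_m(\zeta_{m+1})$ is bounded by a constant, so (13) gives $\varrho_m^\pm\ge r_m>0$ almost surely. In the limit, the curvature of $D^\pm$ and the second derivatives of the $m$-jets along $D^\pm$ are therefore bounded by constants.

In graph coordinates, the chain rule and the bound on $(m+1)$-jets now bound $\partial_u\partial_v\partial^\alpha h$ for $|\alpha|=m$, whenever $u,v$ both come from $F^u$ or both from $F^s$. Among $m+2\ge3$ directions of an adapted basis, two belong to the same summand. So all derivatives of order $m+2$ are bounded, and $Y_{m+2}\subset J_{m+2}$.

By induction, $Y_m\subset J_m$ and $\varrho_m^\pm\ge r_m$ for every $m$. By Arzelà–Ascoli and (12), subsequential limits of the $B_m^\pm$ are discs of uniform size with holonomic lifts to $Y_m$ through $\zeta_m$. They are everywhere tangent to $E^u$ and $E^s$ respectively, so they lie in the corresponding leaves. This gives the discs of Proposition 7 for a dense subset of $Y_m$. Another application of Arzelà–Ascoli gives them for all of $Y_m$. ∎

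## 6. Saturated sets do not exist

We finish the proof of Theorem 4 by showing that the conclusion of Proposition 7 is impossible for large $m$.

Choose $0<\chi\le\chi_+$ so that $\|d\phi_t\|\le Ce^{\chi_+|t|}$, and so that $E^s$ and $E^u$ contract at rate at least $\chi$ in forward and backward time respectively. Put $N=3\chi_+/\chi$, and fix $m$ with $m\chi>(N+4)\chi_+$. Lift the set $Y\subset J_m$ to the universal cover.

A *$u$-path* is a holonomic path in $Y$ whose base path lies in a strong unstable leaf. Its length means the length of the base path. Define *$s$-paths* similarly. The flow preserves both classes.

**Lemma 8.** *Let $\delta$ be small. Suppose a $u$-path and an $s$-path of length at most $\delta$ start at the same jet $\zeta$ and end at $\zeta'$ and $\zeta''$ respectively. Then there are points of $\mathcal D^s_{\zeta'}$ and $\mathcal D^u_{\zeta''}$, each within $C\delta$ of the centre of its disc, whose distance from each other is at most $C\delta^m$.*

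*Proof.* Choose a chart centred at the base point of $\zeta$, whose $z$-plane is the tangent plane $F^u\oplus F^s$ of $\zeta$. Let $G$ be the Taylor polynomial of degree $m$ representing $\zeta$.

Consider a holonomic path in $Y$ of length $O(\delta)$ starting at $\zeta$. Since $Y$ is compact in $J_m$ and $m\ge2$, its tangent plane turns by $O(\delta)$. So the path stays in the chart, and its coordinates $h_\alpha$ are bounded. The differences $h_\alpha-\partial^\alpha G(z)$ vanish initially and are $O(1)$ for $|\alpha|=m$. Integrating the holonomy relations shows that they are $O(\delta^{m-|\alpha|})$. In particular, the base path stays within $C\delta^m$ of the graph of $G$.

This applies to the given $u$-path followed by a path of length $O(\delta)$ in $\mathcal D^s_{\zeta'}$. It also applies to the given $s$-path followed by such a path in $\mathcal D^u_{\zeta''}$.

The projections of the two discs to $z$-space pass within $O(\delta)$ of the origin. Near it they are graphs of small slope over the complementary subspaces $F^s$ and $F^u$. By the contraction principle, they intersect within $O(\delta)$ of the origin. The two points over this intersection are at distance $O(\delta^m)$. ∎

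Fix $\zeta\in Y$ with base point $p$, and fix a large number $R$. Since $b\ge1$, there is an $s$-path from $\zeta$ ending over a point $y$ whose leaf distance from $p$ lies in $[c,1]$. Since $a\ge1$, there is a similar $u$-path starting at $\phi_{-R}\zeta$. Apply $\phi_R$ to obtain a $u$-path from $\zeta$, ending over a point $q$. By (A4), for $\tau,\tau'\ge0$,
$$|c_p(\tau)c_q(\tau)|+|c_p(-\tau')c_y(-\tau')|\ge2\tau+2\tau'+2R-C,\tag{15}$$
with $C$ independent of $R$.

Take $\tau$ very large, and put $\tau'=N\tau$ and $\delta=e^{-\chi\tau}$. Apply $\phi_\tau$ to the $u$-path and divide it into $K\le C_Re^{2\chi_+\tau}$ pieces of length at most $\delta$. Let $\zeta^{(0)},\dots,\zeta^{(K)}$ be the jets at the division points, with base points $q_0=\phi_\tau p,\ \dots,\ q_K=\phi_\tau q$.

We construct points $y_0=\phi_\tau y,\ y_1,\dots,y_K$ such that:

1. $y_i$ is the base endpoint of an $s$-path from $\zeta^{(i)}$ of length at most $C_*\delta$;
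2. $\operatorname{dist}(\phi_{-\tau-\tau'}y_i,\ \phi_{-\tau'}y)\le1$.

The constant $C_*$ will depend on $R$ but not on $\tau$. Both properties hold for $i=0$ if $C_*$ is large.

Suppose $y_0,\dots,y_i$ have been constructed. Lemma 8 gives a point $y_{i+1}\in\mathcal D^s_{\zeta^{(i+1)}}$ within $CC_*\delta$ of $q_{i+1}$. This point is within $C(C_*\delta)^m$ of a point of $W^u(y_i)$ whose leaf distance from $y_i$ is at most $CC_*\delta\le1$. Flowing backward and summing over the steps so far, we get
$$\operatorname{dist}(\phi_{-\tau-\tau'}y_{i+1},\phi_{-\tau'}y)\le CK\Big(e^{-\chi(N+1)\tau}+e^{\chi_+(N+1)\tau}(C_*\delta)^m\Big).$$
By the choice of $N$ and $m$, the right side tends to zero as $\tau\to\infty$. This proves property 2.

To recover property 1 with the same constant, put $\bar y=\phi_{-\tau}y_{i+1}$, $\bar q=\phi_{-\tau}q_{i+1}$ and $o=c_p(0)$. The point $\bar q$ lies on the original $u$-path, so $|o\,c_{\bar y}(\tau)|\le\tau+C_R$. Property 2 gives $|o\,c_{\bar y}(-\tau')|\le\tau'+C_R$. Neither constant depends on $C_*$.

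Geodesics in $\tilde M$ minimize distance. Applying (A2) to $o,\ c_{\bar y}(0),\ c_{\bar y}(\tau),\ c_{\bar y}(-\tau')$ therefore gives
$$|o\,c_{\bar y}(0)|\le C_R+\delta_0 .$$
Since $\bar y\in W^s(\bar q)$, (A3) bounds their leaf distance in terms of $R$ alone. Hence $\operatorname{dist}(q_{i+1},y_{i+1})\le C'_R\delta$, and these two points are joined in $\mathcal D^s_{\zeta^{(i+1)}}$ by a path of length at most $2C'_R\delta$. Choosing $C_*\ge2C'_R$, and then $\tau$ large, closes the induction.

The geodesic of $y_K$ passes within distance 1 of $c_q(\tau)$ at time $0$, and within distance 1 of $c_y(-\tau')$ at time $-\tau-\tau'$. Thus
$$|c_q(\tau)c_y(-\tau')|\le\tau+\tau'+2.$$
Because $q\in W^u(p)$ and $y\in W^s(p)$, the same bound holds for $|c_q(\tau)c_p(-\tau')|$, $|c_p(\tau)c_y(-\tau')|$ and $|c_p(\tau)c_p(-\tau')|$ when $\tau$ is large. By (A2), the left side of (15) is at most $2\tau+2\tau'+4+\delta_0$. For large $R$ this contradicts (15).

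This proves Theorem 4, and with it Theorem 1. ∎
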